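\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\mush}{\mu sh}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
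\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\st}{star}

\title[Rouquier dimension and general position]{The Rouquier dimension of wrapped Fukaya categories by general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using arborealization, Bai and C\^ot\'e proved that the wrapped Fukaya category of a polarized Weinstein pair of dimension $2n$ has Rouquier dimension at most $n$ if $n\leq 3$, and at most $2n-3$ otherwise. We give a short proof which leaves the singularities of the skeleton as they are, and which yields the sharp bound $n$ for every $n$. It follows that Orlov's conjecture holds, in all dimensions, for varieties which are mirror to such a pair.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A triangulated category has Rouquier dimension at most $d$ if a single object produces all the others by means of finite sums, shifts, summands and $d$ cones \cite{Rou}. This note concerns the Rouquier dimension of the partially wrapped Fukaya category $\cW(X,A)$ of a Weinstein pair $(X,A)$. We bound it in terms of the dimension of $X$ and transfer the bound to algebraic geometry by mirror symmetry.

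\subsection{Motivation}
Rouquier showed that $\Rdim D^b\Coh(Y)\geq \dim Y$ for any variety $Y$. Orlov \cite[Conj.~10]{Orl} conjectured that equality holds when $Y$ is smooth and quasi-projective.

Say that a complex variety $Y$ of dimension $n$ has a \emph{polarized Weinstein mirror} if
\[
D^b\Coh(Y)\simeq H^0\Perf\cW(X,A)
\]
for a Weinstein pair $(X,A)$ of real dimension $2n$ such that $X$ carries a Lagrangian plane field. As in \cite{GPS,BC}, the plane field supplies the grading and orientation data. The main theorem of Bai and C\^ot\'e \cite[Thm.~1.2]{BC} states that such a variety satisfies $\Rdim D^b\Coh(Y)=n$ if $n\leq 3$, and $\Rdim D^b\Coh(Y)\leq 2n-3$ if $n\geq 4$.

\subsection{Results}
We prove the following statement, which contains theirs.

\begin{theorem}\label{thm:orlov}
If a complex variety $Y$ of dimension $n$ has a polarized Weinstein mirror, then $\Rdim D^b\Coh(Y)=n$.
\end{theorem}

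In view of Rouquier's lower bound, this reduces to a symplectic statement.

\begin{theorem}\label{thm:main}
Let $(X,A)$ be a Weinstein pair of dimension $2n$, with $A$ possibly empty, equipped with a stable polarization. Then, over any field, $\Rdim\cW(X,A)\leq n$.
\end{theorem}

The bound is attained by the cotangent bundle of the $n$-torus, which is mirror to $(\C^*)^n$. Theorem~\ref{thm:main} also gives a negative answer to the polarized Weinstein case of a question of Hanlon--Hicks--Lazarev \cite[Question~H]{HHL}, who asked whether the Rouquier dimension can exceed $n$.

\subsection{Methods: general position}
Like Bai and C\^ot\'e, we start from the theorem of Ganatra--Pardon--Shende \cite{GPS} which describes $\cW(X,A)$ by microlocal sheaves on the skeleton $\fc$. From there, the argument of \cite{BC} deforms $\fc$ until its singularities are arboreal, using \cite{AGEN} or, as remarked there, \cite{Nad2}. It then triangulates the result, identifies the local categories with representations of trees \cite{Nad1}, and glues. The excess $n-3$ appears because large trees need not be Dynkin diagrams.

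We use none of these steps. In the proof of their theorem, Ganatra--Pardon--Shende thicken $\fc$ by a disk of some large dimension $r$, and realize microlocal sheaves on the thickening as ordinary sheaves on a manifold of dimension $n+r+1$. We take this manifold to be a cylinder $B\times\R$, triangulate $B$, and make two observations.

\begin{enumerate}
\item Over one simplex, a constructible sheaf on $B\times \R$ is a representation of a quiver of type $A$. It is therefore a direct sum of sheaves from a finite list. So we pay one cone for each dimension of $B$, and nothing for $\R$.
\item The $r$ extra dimensions of $B$ cost nothing either. For a generic point $u$ of the disk, the $n$-dimensional slice $\fc\times\{u\}$ avoids all simplices of codimension greater than $n$. A morphism which vanishes near this slice vanishes everywhere, and this lets us discard those simplices.
\end{enumerate}

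\subsection{Earlier work}
The closest result after \cite{BC} is due to Hanlon--Hicks--Lazarev \cite[Thm.~E]{HHL}. By embedding into cotangent bundles, they obtain the bound $n+1$ for Weinstein domains whose polarization is a trivial vector bundle. Bounds for cotangent bundles by the dimension of the base appear in \cite{BC,FH,HHL}. Observation (1) has an approximate counterpart in work of Guillermou--Viterbo--Zhang \cite{GVZ}, who resolve a sheaf on $B\times\R$ along $B$ and decompose it along $\R$ in order to bound an interleaving version of the Rouquier dimension. Thickening in high codimension is Shende's idea \cite{She}. The passage from microlocal to ordinary sheaves is due to Nadler--Shende \cite{NS}, and builds on Guillermou's doubling \cite{Gui}. The two geometric lemmas of Section~\ref{sec:embedding} use only standard techniques.

As far as we know, observation (2) is new, as is its combination with (1).

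\section{Category theory}

\subsection{Notation and conventions}
We fix a field $k$. Categories are $k$-linear and $\Z$-graded, and functors between categories of sheaves are derived. We write $\cC^c$ for the subcategory of compact objects of $\cC$. When we say that a morphism in a dg category is zero, we mean that it is zero in $H^0$.

\subsection{The Rouquier dimension}
Let $G$ be an object of a triangulated category $\cT$. Write $\langle G\rangle_1$ for the class of summands of finite direct sums of shifts of $G$. Inductively, $\langle G\rangle_{d+1}$ consists of the summands of those $E$ which fit into a triangle $E'\to E\to E''\to$ with $E'\in\langle G\rangle_d$ and $E''\in\langle G\rangle_1$. Allowing arbitrary direct sums in this definition gives larger classes $\langle G\rangle_d^{\oplus}$.

Thus $\Rdim\cT\leq d$ means that $\cT=\langle G\rangle_{d+1}$ for some $G$. This condition is unchanged on passing to the opposite category. For an $A_\infty$ category $\cW$ we set $\Rdim\cW=\Rdim H^0\Perf\cW$.

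\begin{lemma}[{\cite[Prop.~2.2.4]{BVdB}}]\label{lem:compact}
Suppose that $\cT$ has arbitrary direct sums and that $E$ and $G$ are compact. If $E\in\langle G\rangle_d^{\oplus}$, then $E\in\langle G\rangle_d$.
\end{lemma}

\subsection{Quivers of type $A$}
Consider a quiver whose underlying graph is a path. An \emph{interval representation} has $k$ at a set of consecutive vertices, identity maps between these, and $0$ elsewhere.

\begin{fact}\label{fact:typeA}
Every object of the unbounded derived category of all representations of such a quiver is a direct sum of shifts of interval representations.
\end{fact}

Indeed, the path algebra is hereditary, so a complex is the sum of its shifted cohomology modules. The finite-dimensional indecomposables are the interval representations \cite{Gab}. Since there are finitely many of them, every module is a direct sum of them \cite{RT}.

\section{Wrapped Fukaya categories and microlocal sheaves}\label{sec:background}

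This section lists the results that we quote.

\subsection{Constructible sheaves}
Relatively compact subanalytic sets are definable in an o-minimal structure \cite{vdDM}. Hence cylindrical cell decomposition, triangulation and the usual rules for dimensions of images and fibers apply to them \cite[Ch.~3, 4, 8]{vdD}.

Let $M$ be a real analytic manifold and let $\Sh(M)$ be the dg category of unbounded complexes of sheaves of $k$-vector spaces. For a locally closed set $S\subseteq M$, we write $\cF_S$ for the extension by zero of $\cF|_S$, and $k_S$ for the extension by zero of the constant sheaf. A sheaf is \emph{constructible} for a stratification if it is locally constant on each stratum. No finiteness is imposed on its stalks.

Given a closed subanalytic isotropic set $D\subseteq S^*M$ and a compact set $K\subseteq M$, let
\[
\Sh_{D,K}(M)\subseteq \Sh(M)
\]
be the full subcategory of sheaves supported in $K$ whose microsupport at infinity lies in $D$.

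\begin{fact}[{\cite[Ch.~8]{KS}, \cite[Sec.~4]{GPS}}]\label{fact:sheaves}\leavevmode
\begin{enumerate}
\item The sheaves which are constructible for a triangulation form the derived category of representations of its face poset. The value of $\cF$ on an open simplex $\tau$ is $\Gamma(\st\tau,\cF)$, and this equals the stalk of $\cF$ at any point of $\tau$.
\item There is one subanalytic stratification of $M$ for which all objects of $\Sh_{D,K}(M)$ are constructible.
\item The subcategory $\Sh_{D,K}(M)$ is closed under limits and colimits, and its inclusion in $\Sh(M)$ has a left adjoint.
\end{enumerate}
\end{fact}

The references state (3) without the support condition. That condition is harmless, because restriction to the open set $M\setminus K$ preserves limits and colimits.

\subsection{Structural facts about wrapped Fukaya categories}
Let $(X,A)$ be a stably polarized Weinstein pair of dimension $2n$, with Liouville form $\lambda$ and relative skeleton $\fc=\fc_X\cup(\fc_A\times\R)$. After a deformation, which does not change $\cW(X,A)$, we may assume that $X$ is real analytic and that $\fc$ is subanalytic and isotropic \cite[Cor.~7.28]{GPS}. In particular $\dim\fc\leq n$.

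A \emph{Liouville domain in $X$} will mean one which has analytic boundary and whose completion is $X$. Every neighborhood of $\fc_X$ contains one, as we see by applying the negative Liouville flow. We give $\C^r$ its radial Liouville form.

\begin{definition}
An \emph{admissible embedding} is an analytic embedding $e\colon F\to S^*M$ of a Liouville domain $F$ in $X\times\C^r$ as a hypersurface, with two properties. The Liouville form is the pullback of a contact form, and the polarization by tangent spaces to the cospheres induces the given stable polarization, up to homotopy. We then put
\[
\Lambda=(\fc\times\R^r)\cap\Int F
\]
and identify $\Lambda$ with its image in $S^*M$. For an open arc $J\subset S^1$, we regard $\Lambda\times J$ as a subset of $S^*(M\times S^1)$, with zero covector along $S^1$.
\end{definition}

Let $\mush_\Lambda$ be the sheaf of categories of microlocal sheaves supported on $\Lambda$. By the construction of \cite{She,NS}, both $\mush_\Lambda$ and $\mush_{\Lambda\times J}$ are pulled back from a sheaf of categories $\mush_\fc$ on $\fc$, which is locally constant along Liouville trajectories. We use this only in the following form.

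\begin{fact}\label{fact:slice}
Let $X_1$ be a Liouville domain in $X$ and let $Q\subset\R^r\times J$ be an open ball. Suppose that $V=(\fc\cap\Int X_1)\times Q$ is contained in $\Lambda\times J$. Then the restriction functor
\[
\mush_{\Lambda\times J}(\Lambda\times J)\longrightarrow\mush_{\Lambda\times J}(V)
\]
is an equivalence, and both sides are equivalent to $\mush_\fc(\fc)$.
\end{fact}

To see this, pull $\mush_\fc$ back to $\fc\times\R^r\times J$. Restricting its global sections to $\Lambda\times J$ is an equivalence by constancy along Liouville trajectories. So is restricting them to $V$, for the same reason and because $Q$ is contractible.

\begin{theorem}[{Ganatra--Pardon--Shende \cite[Thm.~1.4]{GPS}}]\label{thm:gps}
Any admissible embedding determines an equivalence $\Perf\cW(X,A)^{\mathrm{op}}\simeq\mush_\fc(\fc)^c$.
\end{theorem}

The proof of Theorem~\ref{thm:gps} goes through the next result, which replaces microlocal sheaves by ordinary ones.

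\begin{theorem}[{Antimicrolocalization \cite[Sec.~7]{NS}, as used in \cite[Sec.~7]{GPS}}]\label{thm:double}
Fix an admissible embedding. After slightly shrinking $F$, there exist an open arc $J\subset S^1$, a compact subanalytic isotropic set $D\subset S^*(M\times S^1)$ containing $\Lambda\times J$ as an open subset, and a compact set $K\subset M\times S^1$, such that microlocalization
\[
\Sh_{D,K}(M\times S^1)\longrightarrow\mush_{\Lambda\times J}(\Lambda\times J)
\]
is an equivalence.
\end{theorem}

Here $D$ is the \emph{double}: the union of $\Lambda\times J$ and a small Reeb push-off, joined along their boundaries. The set $K$ is a small neighborhood of its front. We will not need these descriptions.

\section{General position and Orlov's conjecture}

It may help to consider first a closed $n$-manifold $\fc$, thickened to $B=\fc\times D^r$, and the category of local systems on $B$. Filtering a local system by the dimensions of the simplices in a triangulation of $B$ gives $n+r+1$ layers. However, a generic slice $\fc\times\{u\}$ meets only simplices of dimension at least $r$, and a map of local systems which vanishes near the slice is zero. We will see that for this reason only the top $n+1$ layers are needed. The general case is the same, with constructible sheaves on $B\times\R$ in place of local systems.

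\subsection{Sheaves on a cylinder}

\begin{proposition}\label{prop:cylinder}
Let $B$ be a real analytic manifold of dimension $N$, let $0\leq n\leq N$, and let $\cC=\Sh_{D,K}(B\times\R)$. There is a compact subanalytic set $Z\subset B$ of dimension less than $N-n$ with the following property. If every morphism in $\cC$ which restricts to zero on $U=(B\setminus Z)\times\R$ is zero, then $\Rdim\cC^c\leq n$.
\end{proposition}

\begin{proof}
\emph{Step 1: slabs.}
Let $\cS$ be the stratification of Fact~\ref{fact:sheaves}(2). Choose a compact subanalytic set $\Sigma\subseteq B$ and a number $a>0$ with $K\subseteq\Sigma\times[-a,a]$. Take a cylindrical cell decomposition of $\Sigma\times[-a,a]$ compatible with $\cS$, and triangulate $\Sigma$ compatibly with the cells of the base. Over each open simplex $\sigma$ we obtain continuous subanalytic functions
\[
-a=f_0<f_1<\dots<f_l=a
\]
such that each graph $\{z=f_i\}$ and each band $\{f_i<z<f_{i+1}\}$ lies in a stratum of $\cS$. Call a union of consecutive graphs and bands over one simplex a \emph{slab}. There are finitely many slabs, and we put
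\[
\cP=\bigoplus_{\text{slabs }I}k_I .
\]
Let $Z$ be the union of the simplices of $\Sigma$ of dimension less than $N-n$.

\emph{Step 2: for $\cF\in\cC$ we have $\cF_U\in\langle\cP\rangle^\oplus_{n+1}$.}
Fix $\sigma$. Linear interpolation identifies $\sigma\times[-a,a]$ with $\sigma\times[0,l]$, taking the graph of $f_i$ to $\sigma\times\{i\}$. In these coordinates $\cF$ is locally constant on each contractible slice $\sigma\times\{z\}$, so it is pulled back from $[0,l]$ \cite[Prop.~2.7.8]{KS}. The sheaf on $[0,l]$ is constructible for the triangulation with integer vertices, whose face poset is a zigzag quiver of type $A_{2l+1}$. By Facts~\ref{fact:sheaves}(1) and~\ref{fact:typeA}, it is a direct sum of shifts of constant sheaves on intervals. Thus $\cF_{\sigma\times\R}$ is a direct sum of shifts of sheaves $k_I$, and lies in $\langle\cP\rangle_1^\oplus$.

Let $W_d$ be the union of the cylinders $\sigma\times\R$ with $\dim\sigma\geq d$. Then $W_{d+1}$ is open in $W_d$, and there are triangles
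\[
\cF_{W_{d+1}}\longrightarrow\cF_{W_d}\longrightarrow\bigoplus_{\dim\sigma=d}\cF_{\sigma\times\R}\longrightarrow .
\]
Since $W_{N+1}=\emptyset$ and $\cF_{W_{N-n}}=\cF_U$, the $n+1$ triangles with $N-n\leq d\leq N$ prove the claim.

\emph{Step 3: a compact object.}
Let $L\colon\Sh(B\times\R)\to\cC$ be left adjoint to the inclusion, and set $\cG=L\cP$. Choose a subanalytic triangulation of $B\times\R$ which refines $\cS$ and in which every slab is a union of simplices. Slabs are relatively compact, so $\cP$ is built by finitely many shifts and cones from the sheaves $k_\tau$ of its open simplices, and hence from the sheaves $k_{\st\tau}$. On $\cC$, the functor $\Hom(k_{\st\tau},-)$ is a stalk functor by Fact~\ref{fact:sheaves}(1), so it commutes with direct sums. The same is then true of $\Hom(\cG,-)=\Hom(\cP,-)$. Therefore $\cG\in\cC^c$.

\emph{Step 4: splitting.}
Let $\cF\in\cC$. Apply $L$ to the map $\cF_U\to\cF$ and complete to a triangle in $\cC$:
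\[
L(\cF_U)\xrightarrow{\ v\ }\cF\xrightarrow{\ w\ }\cF'\longrightarrow .
\]
Under the adjunctions
\[
\Hom(L(\cF_U),\cF')=\Hom(\cF_U,\cF')=\Hom(\cF|_U,\cF'|_U),
\]
the composite $w\circ v=0$ corresponds to $w|_U$. So $w|_U=0$, and the hypothesis gives $w=0$. Hence $\cF$ is a summand of $L(\cF_U)$.

The functor $L$ is exact and preserves direct sums, so Step 2 shows that $\cF\in\langle\cG\rangle_{n+1}^\oplus$. If $\cF$ is compact, then $\cF\in\langle\cG\rangle_{n+1}$ by Step 3 and Lemma~\ref{lem:compact}.
\end{proof}

\subsection{Embedding the skeleton}\label{sec:embedding}
To apply the proposition, we need an admissible embedding for which $M=B\times\R$ and the projection $\Lambda\to B$ has finite fibers. The first lemma provides finiteness. Let $\pi\colon T^*B\to B$ denote the projection.

\begin{lemma}\label{lem:finite}
Let $B$ be a real analytic manifold of dimension $N$, let $O\subset T^*B$ be open and relatively compact, and let $\Gamma\subset O$ be compact and subanalytic with $\dim\Gamma\leq N$. There is an analytic embedding $\phi\colon O\to T^*B$, which is a composite of Hamiltonian flows, such that $\pi\phi\colon\Gamma\to B$ has finite fibers.
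\end{lemma}

\begin{proof}
Embed $B$ analytically in a Euclidean space, and use the induced metric to identify $T^*B$ with $TB$. Let $H$ be the space of polynomials of degree at most $2N+1$ on the Euclidean space. For distinct points $x_0,\dots,x_N\in B$, the linear map
\begin{equation}\label{eq:jets}
H\longrightarrow\bigoplus_{i=0}^N T^*_{x_i}B,\qquad h\longmapsto(dh_{x_i})_i
\end{equation}
is onto. Indeed, one can use the polynomials $\ell(x-x_i)\prod_{j\neq i}|x-x_j|^2$ with $\ell$ linear.

For $h$ in the unit ball $H_1\subset H$, let $\phi_h$ be fiberwise translation by $dh$ followed by the geodesic flow for time $\epsilon$. Then
\[
\pi\phi_h(x,p)=\exp_x\bigl(\epsilon(p+dh_x)\bigr).
\]
Fix $\epsilon>0$ so small that $\epsilon|p+dh_x|$ stays below a uniform injectivity radius for all $(x,p)\in\overline O$ and $h\in H_1$. Let $T$ be the relatively compact subanalytic set of tuples
\[
(h,y,\gamma_0,\dots,\gamma_N)\in H_1\times B\times\Gamma^{N+1}
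\]
such that the points $x_i=\pi(\gamma_i)$ are distinct and $\pi\phi_h(\gamma_i)=y$ for all $i$. Once $y$ and the $\gamma_i$ are fixed, these equations prescribe each $dh_{x_i}$. By \eqref{eq:jets}, they impose $N(N+1)$ independent affine conditions on $h$. Consequently
\[
\dim T\leq N+N(N+1)+\dim H-N(N+1)=\dim H+N,
\]
and there is an $h\in H_1$ over which the fiber $T_h$ has dimension at most $N$.

Suppose that some fiber of $\pi\phi_h|_\Gamma$ is infinite. Then it contains a subanalytic arc. By the choice of $\epsilon$, distinct points of this arc lie over distinct points of $B$. So every $(N+1)$-tuple of distinct points of the arc gives a point of $T_h$, and $\dim T_h\geq N+1$. This is a contradiction, so $\phi=\phi_h$ works.
\end{proof}

\begin{lemma}\label{lem:embed}
For some $r$, there exist a real analytic manifold $B$ of dimension $n+r$ and an admissible embedding $e\colon F\to S^*(B\times\R)$ of a Liouville domain $F$ in $X\times\C^r$, such that the projection $\Lambda\to B$ has finite fibers.
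\end{lemma}

\begin{proof}
We may replace $(X,\fc)$ by $(X\times\C^b,\fc\times\R^b)$ without changing the assertion. So assume that the polarization is a Lagrangian subbundle $\xi\subset TX$. Choose an analytic vector bundle $E\to X$ with $\xi\oplus E\cong\R^r$, and let $B$ be its total space. Then $\dim B=2n+(r-n)=n+r$.

Pull $\lambda$ back to $B$ and restrict this one-form to the zero section. This defines an embedding $s\colon X\to T^*B$ with $s^*\theta=\lambda$, where $\theta$ is the tautological form. In particular, $s$ is symplectic.

We compute its normal bundle. A metric on $\xi$ identifies the symplectic bundle $TX$ with $\xi\otimes\R^2$. Using a torsion-free connection, we can then write
\[
s^*T(T^*B)\cong(\xi\otimes T^*\R^2)\oplus(E\otimes\C),\qquad ds(v)=\bigl((v,\nabla_v\lambda),0\bigr).
\]
A shear preserving the vertical polarization removes the symmetric part of $\nabla\lambda$. The antisymmetric part is $\frac12d\lambda$, so $ds$ becomes $\mathrm{id}_\xi\otimes j$ for a fixed linear symplectic injection $j\colon\R^2\to T^*\R^2=\C^2$. The group $\mathrm{Sp}(4,\R)$ is connected and acts transitively on such injections, so we can move $j$ to the inclusion of the first factor. We obtain a symplectic isomorphism
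\[
s^*T(T^*B)\cong TX\oplus\bigl((\xi\oplus E)\otimes\C\bigr)=TX\oplus\C^r
\]
under which $ds$ is the inclusion of $TX$ and the vertical polarization is homotopic to $\xi\oplus\R^r$.

By the symplectic neighborhood theorem, $s$ extends to a codimension zero symplectic embedding $\iota$ of a tubular neighborhood of $X_0\times\{0\}\subset X\times\C^r$, where $X_0$ is a Liouville domain in $X$. We may take $\iota$ analytic: approximate the trivialization of the normal bundle by an analytic one, and note that Moser's argument preserves analyticity. Let $\lambda'$ be the Liouville form of $X\times\C^r$. The closed form $\lambda'-\iota^*\theta$ pulls back to zero on $X_0\times\{0\}$, so it is exact.

Choose a Liouville domain $F$ inside the tubular neighborhood. Apply Lemma~\ref{lem:finite} to $\Gamma=\iota(F\cap(\fc\times\R^r))$, with $O$ a neighborhood of $\iota(F)$. Since $\phi$ is exact, we have $\lambda'=(\phi\iota)^*\theta+dg$ near $F$ for some analytic function $g$. Put
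\[
e=(\phi\iota,g)\colon F\longrightarrow T^*B\times\R=J^1B\subset S^*(B\times\R).
\]
Then $e^*(\theta+dz)=\lambda'$. The polarizations agree because $\phi$ is isotopic to the inclusion through symplectic embeddings. The projection $\Lambda\to B$ is $\pi\phi\iota$, which has finite fibers.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the admissible embedding of Lemma~\ref{lem:embed}, and let $J$, $D$ and $K$ be as in Theorem~\ref{thm:double}. Write $M\times S^1=B'\times\R$, where $B'=B\times S^1$ has dimension $n+r+1$, and put $\cC=\Sh_{D,K}(B'\times\R)$. By Theorems~\ref{thm:gps} and~\ref{thm:double} and Fact~\ref{fact:slice},
\[
\Perf\cW(X,A)^{\mathrm{op}}\simeq\cC^c .
\]
Proposition~\ref{prop:cylinder} provides a compact subanalytic set $Z\subset B'$ with $\dim Z\leq r$. It remains to show that a morphism in $\cC$ which restricts to zero on $U=(B'\setminus Z)\times\R$ is zero.

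Choose a Liouville domain $X_1$ in $X$ and a closed ball $Q_0\subset\R^r\times J$ with $(\fc\cap X_1)\times Q_0\subset\Lambda\times J$. The projection
\[
(\fc\cap X_1)\times Q_0\longrightarrow B'
\]
is subanalytic with finite fibers, so the preimage of $Z$ is a compact subanalytic set of dimension at most $r$. As $\dim Q_0=r+1$, the image of this set in $Q_0$ misses some open ball $Q\subset Q_0$. In other words,
\[
V=(\fc\cap\Int X_1)\times Q\quad\text{is contained in}\quad S^*U .
\]
Microlocalization to $V$ therefore factors through restriction to $U$. On the other hand, microlocalization $\cC\to\mush_{\Lambda\times J}(V)$ is an equivalence, by Theorem~\ref{thm:double} and Fact~\ref{fact:slice}. So a morphism in $\cC$ which restricts to zero on $U$ is zero, and Proposition~\ref{prop:cylinder} gives $\Rdim\cW(X,A)=\Rdim\cC^c\leq n$.
\end{proof}

\subsection{Application to Orlov's conjecture}

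\begin{proof}[Proof of Theorem~\ref{thm:orlov}]
The mirror equivalence and Theorem~\ref{thm:main} give $\Rdim D^b\Coh(Y)\leq n$. The opposite inequality holds for every reduced separated scheme of finite type and dimension $n$ over a field \cite[Prop.~7.17]{Rou}.
\end{proof}

\end{document}
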